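\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\ov}{\operatorname{ov}}
\newcommand{\Fix}{\textsc{Fix}}
\newcommand{\head}[1]{\par\medskip\noindent\textit{#1.}\hspace{0.5em}}

\title{Metastability and the threshold of the Moser--Tardos algorithm\\ on random $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

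\begin{document}
\maketitle

\begin{abstract}
We locate the density at which the Moser--Tardos resampling algorithm stops being efficient on random $k$-SAT. Consider a random formula with $n$ variables and about $\alpha n$ clauses of large fixed width $k$. We prove that the threshold is $\alpha=(1+o_k(1))2^{k+1}/k^2$. Below it, the algorithm halts after $O(n/k^2)$ resamplings. Above it, the algorithm needs $\exp(\Omega(n/k^2))$ resamplings, even at densities where the formula is easy for other methods. The threshold is the same for uniformly random selection, a fixed order, a cyclic scan, parallel rounds and Moser's recursive implementation. For the first four, we also show that a linear number of clauses remain violated throughout an exponentially long time. The proof combines a count of the clauses that a run has never examined with a moment estimate for independent runs on the same formula. It uses no information about the geometry of the set of solutions.
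\end{abstract}

\noindent\textbf{Keywords.} Moser--Tardos algorithm; Random $k$-SAT; Lov\'asz local lemma; Metastability.

\medskip
\noindent\textbf{Mathematics Subject Classification.} Primary 68Q87; Secondary 60C05, 68W20, 60J10.

\tableofcontents

\section{Introduction}

A randomized search may be certain to find a solution and still fail to do so in any reasonable time. If a repair creates more defects on average than it removes, the number of defects settles at a positive level, and only an exceptional fluctuation brings it to zero. The search is then \emph{metastable}. Its running time is governed by the probability of that fluctuation, however many solutions there are.

The algorithm of Moser and Tardos \cite{Mos09,MT10} is a basic example of such a search. Starting from a random assignment, it repeatedly selects a violated constraint and redraws all of its variables. It is efficient under the hypothesis of the Lov\'asz local lemma \cite{EL75}. Kolipaka and Szegedy \cite{KS11} extended this guarantee to Shearer's bound \cite{She85}. Harris \cite{Har16} went further by using the way in which constraints disagree, and He, Li and Sun \cite{HLS23} showed that Shearer's bound can be exceeded on every non-chordal dependency graph.

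These results give sufficient conditions. Where the algorithm actually ceases to work is a question raised by Szegedy \cite{Sze13} and restated in \cite{HLS23}. Catarata, Corbett, Stern, Szegedy, Vyskocil and Zhang \cite{CCS17} studied it experimentally on parametrized families of instances. They observed phase transitions, beyond which the algorithm settles in a metastable equilibrium. Rigorous exponential lower bounds are available for specially constructed instances, such as the $3$-CNF formulas of Gao, He and Jiang \cite{GHJ26}. To our knowledge, the transition has not been located for random $k$-SAT.

More is known about Walksat, which flips a single random variable of a violated clause. Semerjian and Monasson \cite{SM03} and Barthel, Hartmann and Weigt \cite{BHW03} described its metastable regime by non-rigorous rate equations, which predict a transition near $2^k/k$ clauses per variable. Coja-Oghlan and Frieze \cite{CF14} proved that it runs in linear time up to density $2^k/(25k)$. Coja-Oghlan, Haqshenas and Hetterich \cite{CHH17} proved that it needs exponential time above density $C2^k(\log k)^2/k$. Their lower bound applies in the range where the set of solutions is shattered, which is known to occur above density $(1+o_k(1))2^k(\log k)/k$ \cite{AC08}.

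In this paper we determine the threshold of the Moser--Tardos algorithm on random $k$-SAT, asymptotically in $k$. It is
\[
\alpha_k:=\frac{2^{k+1}}{k^2}.
\]
At this density a variable occurs on average in $2^{k+1}/k$ clauses. This is asymptotically $e$ times the number of occurrences allowed by the local lemma, whose tightness in the worst case was proved by Gebauer, Szab\'o and Tardos \cite{GST16}. On the other hand, $\alpha_k$ is smaller by a factor of order $k$ than densities at which Walksat succeeds. The two algorithms are therefore exponentially separated on typical formulas.

The main difficulty is that the formula is drawn only once. The method of deferred decisions describes a short run, but an exponentially long run has time to meet every clause. We therefore prove an estimate for short runs which holds simultaneously from all starting assignments, and apply it at every time.

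\subsection{The model}

A clause is a disjunction of $k$ literals on distinct variables among $x_1,\dots,x_n$. Let $\cC$ be the set of all $2^k\binom nk$ clauses. The random formula $\Phi\subset\cC$ contains each clause independently with probability $q:=\alpha n/|\cC|$. The width $k$ and the density $\alpha>0$ are fixed, and $n\to\infty$.

For an assignment $\sigma\in\{0,1\}^n$, let $V(\sigma)\subset\cC$ be the set of all clauses that $\sigma$ violates, whether or not they belong to $\Phi$. It contains one clause for each set of $k$ variables. The natural unit for both time and numbers of clauses is
\begin{equation}\label{eq:L}
L:=\frac{2n}{k^2},\qquad\text{since}\qquad q\,|V(\sigma)|=\frac{\alpha}{\alpha_k}\,L .
\end{equation}

\head{The algorithm}
The initial assignment $\sigma_0$ is uniform. At step $t\ge1$, a clause of $\Phi\cap V(\sigma_{t-1})$ is selected and \emph{resampled}: its $k$ variables receive independent uniform values, which gives $\sigma_t$. The algorithm halts when no clause of $\Phi$ is violated. We write $\tau\le\infty$ for the number of steps, and
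\[
U_t:=|\Phi\cap V(\sigma_t)|,\qquad 0\le t\le\tau .
\]
The symbol $\PP$ refers to all the randomness, and $\PP^\Phi$ is the conditional probability given $\Phi$.

\head{Selection rules}
The clause to be resampled is chosen by a rule, on which we impose one of two assumptions.
\begin{enumerate}[label=\textbf{(H\arabic*)},ref=(H\arabic*)]
\item\label{H1} The choice at step $t$ depends on $\Phi$ only through the sets $\Phi\cap V(\sigma_u)$, $u<t$. It may also use the past of the run and private randomness.
\item\label{H2} The rule has a memory of $n$ bits, with a fixed initial value. At each step it orders $V(\sigma)$, as a function of the current assignment $\sigma$, the memory and fresh private randomness. It selects the first clause in this order that belongs to $\Phi$. The new memory is a function of the same data, the selected clause and the new assignment.
\end{enumerate}
Assumption \ref{H2} implies \ref{H1}. It holds for the following four implementations.
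\begin{itemize}
\item \emph{Uniform selection}: the order is uniformly random.
\item \emph{Fixed order}: the order is induced by an order of $\cC$ chosen independently of $\Phi$.
\item \emph{Cyclic scan}: the fixed order is read cyclically, starting after the last resampled clause, which is kept in memory.
\item \emph{Parallel rounds}: in each round a maximal set of disjoint violated clauses is chosen greedily in a fixed order, and resampled. Here the memory holds the set of variables already used in the round, and the clauses disjoint from this set are placed first.
\end{itemize}
Moser's recursive implementation, recalled in Section~\ref{sec:rec}, satisfies \ref{H1}. Its stack may be too large for \ref{H2}, and we treat it separately.

\subsection{Main results}

Our main theorem says that above $\alpha_k$ the algorithm does not even approach a solution for an exponentially long time.

\begin{thm}[Exponentially long confinement]\label{thm:slow}
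Fix $\lambda>1$ and $0<\varepsilon<\lambda-1-\log\lambda$, and set
\begin{equation}\label{eq:yc}
y:=\lambda-1-\log\lambda-\varepsilon,\qquad c:=\frac{\varepsilon^2}{20\lambda}.
\end{equation}
There is $k_0$ such that the following holds for $k\ge k_0$, for $\lambda\alpha_k\le\alpha\le2^k$, and for every rule satisfying \ref{H2}. With probability $1-O(n^{-2})$, the formula $\Phi$ is such that
\begin{equation}\label{eq:slow}
\PP^\Phi\Bigl(\min_{0\le t\le T\wedge\tau}U_t\le yL\Bigr)\le(1+T)e^{-cL}\qquad\text{for all }T\ge0 .
\end{equation}
\end{thm}

\begin{thm}[Linear running time]\label{thm:fast}
Fix $0<\lambda<1$ and $\varepsilon>0$. There is $k_0$ such that, for $k\ge k_0$, for $\alpha\le\lambda\alpha_k$, and for every rule satisfying \ref{H1},
\[
\PP\Bigl(\tau\le\Bigl(\frac{\lambda}{1-\lambda}+\varepsilon\Bigr)L\Bigr)=1-O(n^{-2}).
\]
\end{thm}

Together with the treatment of the recursive implementation, these theorems give the threshold.

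\begin{cor}[Sharp threshold]\label{cor:threshold}
For every $\gamma\in(0,1)$ there are $k_0,C_\gamma,c_\gamma>0$ with the following property. Let $k\ge k_0$, and use either a rule satisfying \ref{H2} or Moser's recursive implementation. Then, with probability tending to one,
\[
\tau\le C_\gamma\frac{n}{k^2}\quad\text{if }\alpha\le(1-\gamma)\alpha_k,
\qquad\qquad
\tau\ge\exp\Bigl(c_\gamma\frac{n}{k^2}\Bigr)\quad\text{if }\alpha\ge(1+\gamma)\alpha_k .
\]
The same holds if $\Phi$ is a uniformly random set of exactly $\lfloor\alpha n\rfloor$ clauses.
\end{cor}

\begin{rmk}[Scope]
The threshold is asymptotic in $k$, and the results say nothing about small widths such as $k=3$. They do not cover rules that inspect the whole formula before choosing a clause. We do not claim that the constants $y$ and $c$ are optimal.
\end{rmk}

\head{Contributions}
The proof of Theorem~\ref{thm:slow} has three ingredients.

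First, we show that a run moves through the cube at nearly maximal speed, whatever its starting point and selection rule. This uses only an expansion property of $\Phi$ and the freshness of the resampled bits. It follows that a definite fraction of $V(\sigma_t)$ has become violated only recently.

Second, we reveal $\Phi$ only through the queries made by the selection rule. Each step then discovers at most one clause. If the final assignment is nearly satisfying, the last steps have examined many new clauses and found too few in $\Phi$. This is a binomial large deviation. With this way of revealing $\Phi$, we never have to follow the violated clauses that were not selected.

Third, this deviation has probability $e^{-\Theta(n/k^2)}$, which is too large for a union bound over $2^n$ starting points. We apply it to $O(k^2)$ independent runs from the same point. The runs separate quickly, so the probabilities multiply. The use of many independent walks to obtain bounds uniform in the starting point is known from random walks on random graphs; see Bordenave, Caputo and Salez \cite{BCS18}. Deferred decisions and expansion are standard tools for random formulas, and are used for Walksat in \cite{CF14}.

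\head{Organization of the paper}
Section~\ref{sec:prelim} shows that a run seldom resamples a variable twice. Section~\ref{sec:geom} bounds the overlap between the sets $V(\sigma)$ at different times and in different runs. Theorem~\ref{thm:slow} is proved in Section~\ref{sec:proof} and Theorem~\ref{thm:fast} in Section~\ref{sec:fast}. Section~\ref{sec:rec} treats the recursive implementation and proves Corollary~\ref{cor:threshold}. The expansion property is checked in Appendix~\ref{app:exp}.

\section{Preliminary estimates}\label{sec:prelim}

Parameters are chosen in the following order: first $\lambda$ and $\varepsilon$, then a small $\eta\in(0,1/200]$, then a large $k$, and finally $n\to\infty$. We omit integer parts of quantities proportional to $n$. Restoring them changes the exponents below by $O(1)$. We set
\[
W:=\sqrt k\,L .
\]

\subsection{Estimates for the formula}

We call $\Phi$ \emph{expanding} if every set of $j\le2W$ of its clauses involves at least $(1-\eta)kj$ variables. Let $\cE$ be this event.

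\begin{lem}[Expansion]\label{lem:exp}
If $k$ is large enough in terms of $\eta$, and $\alpha\le2^k$, then $\PP(\cE^c)=O(n^{-2})$.
\end{lem}

The proof is a first moment computation, postponed to Appendix~\ref{app:exp}.

\subsection{Estimates for a run}

A \emph{run} is a sequence $\sigma_0,\sigma_1,\dots$ in which each step resamples a violated clause of $\Phi$ with fresh bits. In this section the starting point and the selection are arbitrary. For an interval $I$ of steps of the run, define:
\begin{itemize}
\item $\ch(I)$, the number of pairs $(t,x)$ such that step $t\in I$ changes the value of the variable $x$;
\item $\rep(I)$, the number of steps in $I$ whose clause is resampled again later in $I$;
\item $\ov(I)$, equal to $k|I|$ minus the number of distinct variables resampled in $I$.
\end{itemize}
Thus $\ov(I)$ counts the values drawn in $I$ that are overwritten in $I$. A step is \emph{weak} if it changes at most $k/4$ variables.

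Fix $s>0$, independent of $k$, and put $\ell:=sL$. A run is \emph{regular} if every interval $I$ of at least $\ell$ steps among its first $2W$ steps satisfies
\begin{equation}\label{eq:regular}
\bigl|\ch(I)-\tfrac12k|I|\bigr|\le\eta k|I|
\qquad\text{and contains at most $\eta|I|$ weak steps.}
\end{equation}

\begin{lem}[Regularity]\label{lem:regular}
Fix $M>0$. If $k$ is large enough in terms of $s,\eta,M$, a run fails to be regular with probability at most $e^{-ML}$, for all large $n$. This holds conditionally on $\Phi$ and on any runs completed beforehand.
\end{lem}

\begin{proof}
The indicators that the successive drawn values differ from the current ones are independent fair bits. If the run halts, extend them by further independent bits. By Hoeffding's inequality, the first condition fails for a given $I$ with probability at most $2e^{-2\eta^2k|I|}$, and a step is weak with probability at most $e^{-k/8}$. The second condition therefore fails with probability at most $2^{|I|}e^{-\eta k|I|/8}$. Sum over at most $4W^2$ intervals, each with $|I|\ge sL$.
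\end{proof}

\begin{lem}[Few repetitions]\label{lem:rep}
Suppose that $\Phi$ is expanding and the run is regular. Every interval $I$ of at least $\ell$ steps among the first $2W$ steps satisfies
\[
\rep(I)\le9\eta|I|,\qquad \ov(I)\le10\eta k|I| .
\]
\end{lem}

\begin{proof}
Let $f(C)$ be the number of times the clause $C$ is resampled in $I$. Applying expansion to each level set $\{C:f(C)\ge j\}$ and summing over $j\ge1$ gives
\[
\sum_x\max_{C\ni x}f(C)\ge(1-\eta)k\sum_Cf(C)=(1-\eta)k|I| .
\]
Since $\sum_x\sum_{C\ni x}f(C)=k|I|$, it follows that
\begin{equation}\label{eq:minor}
\sum_x\Bigl(\sum_{C\ni x}f(C)-\max_{C\ni x}f(C)\Bigr)\le\eta k|I| .
\end{equation}
For each variable $x$, list in order the clauses that resample it in $I$. Call two consecutive entries a \emph{handover} if they are different clauses. Fix a most frequent clause in the list. Every handover contains an entry other than this clause, and every entry belongs to at most two handovers. By \eqref{eq:minor}, there are at most $2\eta k|I|$ handovers in all.

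Now take a step $t$ which is counted in $\rep(I)$ and is not weak, and let $C$ be its clause. The step makes more than $k/4$ literals of $C$ true. Each of them must become false again before $C$ can next be selected. The next resampling of each of these variables is therefore made by a clause other than $C$. So more than $k/4$ handovers begin at step $t$, and there are at most $8\eta|I|$ such steps. Adding the weak steps gives $\rep(I)\le9\eta|I|$.

The number of distinct clauses resampled in $I$ is $|I|-\rep(I)$. By expansion they involve at least $(1-\eta)(1-9\eta)k|I|\ge(1-10\eta)k|I|$ variables.
\end{proof}

\section{The clauses violated along a run}\label{sec:geom}

\head{Heuristic derivation}
The following computation explains the threshold and is not used in the proofs. Suppose that $\alpha=\lambda\alpha_k$. A step changes about $k/2$ variables, and so replaces a fraction about $k^2/(2n)=1/L$ of the set $V(\sigma)$. By \eqref{eq:L}, it creates about $\lambda$ violated clauses. It repairs the selected clause, and about $U_t/L$ others that happen to contain a changed variable. With time measured in units of $L$, the ratio $u=U_t/L$ should therefore follow
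\[
u'=\lambda-1-u .
\]
For $\lambda<1$ the solution reaches zero. For $\lambda>1$ it is attracted to the stable equilibrium $\lambda-1$. This reasoning assumes that the clauses entering $V(\sigma)$ have not been examined before. We now quantify that assumption.

\head{Choice of parameters}
In this section and the next, $\lambda>1$ and $\varepsilon$ are as in Theorem~\ref{thm:slow}. Set
\[
s:=\log\lambda,\qquad \ell:=sL,\qquad \delta:=\frac{\varepsilon}{6\lambda}.
\]
Choose an integer $A\ge\max(s,1)$, and then $\eta\le1/200$, such that
\begin{equation}\label{eq:param}
3e^{-A/2}\le\delta,\qquad e^{42\eta A}\le1+\delta .
\end{equation}

All overlap estimates come from one observation. Let $\Sigma$ be a family of assignments, each of which differs from $\sigma$ on every variable of a set $Z$. A clause violated by $\sigma$ and by a member of $\Sigma$ contains no variable of $Z$. Since $k/n=2/(kL)$,
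\begin{equation}\label{eq:avoid}
\frac{\bigl|V(\sigma)\cap\bigcup_{\sigma'\in\Sigma}V(\sigma')\bigr|}{|V(\sigma)|}
\le\frac{\binom{n-|Z|}{k}}{\binom nk}
\le\exp\Bigl(-\frac{2|Z|}{kL}\Bigr).
\end{equation}

\subsection{Overlap with the past of the run}

\begin{lem}\label{lem:past}
Suppose that $\Phi$ is expanding and that a regular run makes at least $t$ steps, where $\ell\le t\le2W$. Then
\[
\Bigl|V(\sigma_t)\cap\bigcup_{0\le u\le t-\ell}V(\sigma_u)\Bigr|\le\Bigl(\frac1\lambda+2\delta\Bigr)|V(\sigma_t)| .
\]
\end{lem}

\begin{proof}
For $0\le a\le b\le t-\ell$, let $Z(a,b)$ be the set of variables that are resampled exactly once in $(a,t]$, at a step of $(b,t]$ which changes their value. Each $\sigma_u$ with $a\le u\le b$ differs from $\sigma_t$ on all of $Z(a,b)$.

The variables resampled more than once in $(a,t]$ account for at most $2\ov((a,t])$ drawn values. By \eqref{eq:regular} and Lemma~\ref{lem:rep},
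\begin{equation}\label{eq:Z}
|Z(a,b)|\ge\ch((b,t])-2\ov((a,t])\ge\bigl(\tfrac12-\eta\bigr)k(t-b)-20\eta k(t-a).
\end{equation}

For the recent past, take $a=\max(t-AL,0)$ and $b=t-\ell$. Then \eqref{eq:Z} gives
\[
\frac{2|Z(a,b)|}{kL}\ge s-2\eta s-40\eta A\ge s-42\eta A .
\]
By \eqref{eq:avoid} and \eqref{eq:param}, these times cover a fraction at most $e^{-s}(1+\delta)\le1/\lambda+\delta$ of $V(\sigma_t)$.

For the remaining times, take $b=t-jL$ and $a=\max(b-L,0)$, for each integer $j\ge A$ with $jL\le t$. Since $t-a\le2jL$, we obtain
\[
|Z(a,b)|\ge\bigl(\tfrac12-41\eta\bigr)kjL\ge\tfrac14kjL .
\]
The $j$th block of times thus covers a fraction at most $e^{-j/2}$. Finally, $\sum_{j\ge A}e^{-j/2}\le3e^{-A/2}\le\delta$.
\end{proof}

\subsection{Overlap with another run}

Let $(\sigma'_u)_{0\le u\le t'}$ be another run, with $t'\le2W$. Its \emph{checkpoints} are the assignments $\sigma'_{jL}$ with $j$ an integer and $0\le jL\le t'$. There are at most $2\sqrt k+1$ of them. A run $(\sigma_u)$ \emph{escapes} $(\sigma'_u)$ at time $t$ if, for each checkpoint, at least $(\frac12-\eta)kt$ of the $kt$ values drawn in its first $t$ steps differ from the value that the checkpoint gives to the same variable.

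\begin{lem}\label{lem:other}
Suppose that $\Phi$ is expanding, and that a regular run escapes $(\sigma'_u)$ at a time $t\in[W,2W]$. If $k$ is large enough, then
\[
\Bigl|V(\sigma_t)\cap\bigcup_{0\le u\le t'}V(\sigma'_u)\Bigr|\le(2\sqrt k+1)e^{-\sqrt k/2}\,|V(\sigma_t)| .
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:rep}, at most $10\eta kt$ of the drawn values are overwritten by time $t$. Hence $\sigma_t$ differs from each checkpoint on at least $(\frac12-11\eta)kt$ variables. In the $L$ steps that follow a checkpoint, the other run changes at most $kL\le kt/\sqrt k$ variables. For large $k$, all the assignments of this block therefore differ from $\sigma_t$ on a common set of at least $kt/4$ variables. By \eqref{eq:avoid}, the block covers a fraction at most $e^{-t/(2L)}\le e^{-\sqrt k/2}$ of $V(\sigma_t)$. Sum over the checkpoints.
\end{proof}

\section{Proof of Theorem~\ref{thm:slow}}\label{sec:proof}

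Throughout this section, $\lambda\alpha_k\le\alpha\le2^k$. By \eqref{eq:L},
\begin{equation}\label{eq:size}
|V(\sigma)|\ge\lambda L/q\qquad\text{for every }\sigma .
\end{equation}
The argument has three parts.
\begin{itemize}
\item[(1)] Averaging over $\Phi$, we bound the probability that several independent runs all end with few violated clauses.
\item[(2)] We deduce that, for a typical $\Phi$, such an ending is unlikely from every starting state.
\item[(3)] We apply this bound to the $W$ steps that precede each time $t\le T$.
\end{itemize}

The first two parts are stated in a form that also covers the recursive implementation. A \emph{search procedure} consists of an initial assignment and a way of producing, at each step, an ordered list of clauses violated by the current assignment. The list may depend on the earlier assignments, the previously resampled clauses and private randomness, but not otherwise on $\Phi$. The procedure \emph{queries} the listed clauses in order, asking whether they belong to $\Phi$. It resamples the first one that does, and halts if none does. The list need not contain all of $V(\sigma)$.

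For a search procedure, define
\[
N_t:=\bigl|\Phi\cap\bigl(V(\sigma_t)\setminus V(\sigma_0)\bigr)\bigr|\le U_t,
\qquad
B_t:=\{\text{at least $t$ steps are made, and }N_t\le yL\}.
\]

\subsection{Independent runs on the same formula}

\begin{lem}[Moment estimate]\label{lem:moment}
Let $r:=\lceil k^2/c\rceil$. If $k$ is large enough, the following hold for all large $n$ and every search procedure.
\begin{enumerate}[label=(\roman*)]
\item For $W\le t\le2W$, we have $\EE\bigl[\mathbf 1_{\cE}\,\PP^\Phi(B_t)^r\bigr]\le e^{-2crL}$.
\item For $0\le t\le W$, we have $\PP(\cE,\text{ at least $t$ steps are made},\ U_t\le yL)\le e^{-2cL}$.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with (i). Its left-hand side is the probability that $\cE$ holds and that $B_t$ occurs in each of $r$ runs of the procedure, made on the same formula with independent randomness.

\head{Step 1: Revealing the formula}
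Perform the runs one after another, stopping each after at most $t$ steps. When a run completes $t$ steps, make a \emph{final check}, which queries every clause of $V(\sigma_t)\setminus V(\sigma_0)$. Call a query \emph{new} if that clause has not been queried before, in this run or an earlier one. Each query is chosen from earlier answers and from randomness independent of $\Phi$. The answers to the successive new queries are therefore independent Bernoulli variables with parameter $q$.

The \emph{window} of a run consists of its searches from $\sigma_{t-\ell},\dots,\sigma_{t-1}$ and its final check. Set
\[
K:=\Bigl(\lambda-1-\frac\varepsilon2\Bigr)\frac Lq .
\]
Let $F_i$ be the event that at least one of the following happens in the $i$th run.
\begin{enumerate}[label=(\alph*)]
\item The run is not regular.
\item It makes $t$ steps, but fails to escape one of the earlier runs at time $t$.
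\item Its window contains at least $K$ new queries, and at most $(\lambda-1-\varepsilon)L$ of the first $K$ receive a positive answer.
\end{enumerate}
The event $F_i$ is determined by the first $i$ runs, including their final checks. Its definition does not involve $\cE$.

\head{Step 2: The probability of $F_i$}
Condition on the first $i-1$ runs. By Lemma~\ref{lem:regular}, (a) has probability at most $e^{-3cL}$ for large $k$.

The checkpoints of the earlier runs are now fixed. Each drawn value differs from a given checkpoint with probability $1/2$, independently of the past. By Hoeffding's inequality, (b) has probability at most $r(2\sqrt k+1)e^{-2\eta^2kW}$, which is at most $e^{-3cL}$ for large $k$ and $n$.

The window begins at a stopping time of the revealing process. Chernoff's bound therefore shows that (c) has probability at most
\begin{equation}\label{eq:chernoff}
\PP\Bigl(\mathrm{Bin}(K,q)\le Kq-\frac{\varepsilon L}2\Bigr)
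\le\exp\Bigl(-\frac{\varepsilon^2L^2}{8Kq}\Bigr)
\le\exp\Bigl(-\frac{\varepsilon^2L}{8\lambda}\Bigr)=e^{-5cL/2}.
\end{equation}
For large $n$, the conditional probability of $F_i$ is thus at most $e^{-2cL}$. Consequently,
\begin{equation}\label{eq:product}
\PP(F_1\cap\dots\cap F_r)\le e^{-2crL}.
\end{equation}

\head{Step 3: On $\cE$, the event $B_t$ for the $i$th run implies $F_i$}
Suppose that $\cE$ holds, that the $i$th run makes $t$ steps, and that $F_i$ fails. Let $\cR$ be the union of the sets $V(\sigma_u)$, $u\le t-\ell$, of this run and of the sets $V(\sigma')$ for all assignments $\sigma'$ visited by the earlier runs. It contains $V(\sigma_0)$ and every clause queried before the window.

Since $r=O(k^2)$, we have $r(2\sqrt k+1)e^{-\sqrt k/2}\le\delta$ for large $k$. Lemmas~\ref{lem:past} and~\ref{lem:other}, together with \eqref{eq:size}, then give
\[
|V(\sigma_t)\setminus\cR|\ge\Bigl(1-\frac1\lambda-3\delta\Bigr)\frac{\lambda L}q=K .
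\]
Each clause of $V(\sigma_t)\setminus\cR$ is queried for the first time during the window, at the latest in the final check. The window therefore contains at least $K$ new queries. As (c) fails, more than $(\lambda-1-\varepsilon)L$ of them are positive.

On the other hand, each of the $\ell$ searches in the window stops at its first positive answer, and the final check has $N_t$ positive answers. Hence
\[
N_t>(\lambda-1-\varepsilon)L-\ell=yL,
\]
so $B_t$ does not occur. Together with \eqref{eq:product}, this proves (i).

\head{Step 4: Short times}
For $\ell\le t\le W$, apply Steps 1--3 to a single run. There is no earlier run, so condition (b) and Lemma~\ref{lem:other} are not needed. Since $N_t\le U_t$, this proves (ii) for these times.

For $t<\ell$, let the window consist of all $t$ searches and a final check of the whole of $V(\sigma_t)$. By \eqref{eq:size}, it contains at least $K$ new queries. If $U_t\le yL$, at most $\ell+yL=(\lambda-1-\varepsilon)L$ of them are positive. The bound \eqref{eq:chernoff} applies again.
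\end{proof}

\subsection{An estimate uniform in the starting state}

\begin{prop}\label{prop:uniform}
Let $k$ be large enough, and fix a family of at most $4^n$ search procedures. With probability $1-O(n^{-2})$, the formula $\Phi$ is such that
\[
\PP^\Phi(B_t)\le e^{-cL}\qquad\text{for every procedure of the family and every }t\in[W,2W].
\]
\end{prop}

\begin{proof}
For one procedure and one time, Markov's inequality and Lemma~\ref{lem:moment}(i) give
\[
\PP\bigl(\cE,\ \PP^\Phi(B_t)>e^{-cL}\bigr)\le e^{crL}e^{-2crL}\le e^{-2n},
\]
because $crL\ge k^2L=2n$. The union bound gives $(W+1)4^ne^{-2n}$, which is exponentially small. Lemma~\ref{lem:exp} bounds $\PP(\cE^c)$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Under \ref{H2}, the assignment and the memory form a Markov chain given $\Phi$. Started from any of its at most $4^n$ states, this chain is a search procedure. Suppose that $\Phi$ satisfies the conclusion of Proposition~\ref{prop:uniform} for this family. For $t\ge W$, the Markov property at time $t-W$ gives
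\begin{equation}\label{eq:late}
\PP^\Phi(\tau\ge t,\ U_t\le yL)\le e^{-cL}.
\end{equation}

For the earlier times, average Lemma~\ref{lem:moment}(ii) over $\sigma_0$, sum over $t<W$, and apply Markov's inequality. Outside an event of probability at most $\PP(\cE^c)+We^{-cL}$, the formula satisfies
\begin{equation}\label{eq:early}
\PP^\Phi\bigl(\text{there is }t<W\text{ with }\tau\ge t\text{ and }U_t\le yL\bigr)\le e^{-cL}.
\end{equation}
Adding \eqref{eq:early} and the bounds \eqref{eq:late} for $W\le t\le T$ proves \eqref{eq:slow}.
\end{proof}

\section{Linear running time below the threshold}\label{sec:fast}

Below $\alpha_k$, the run meets new clauses of $\Phi$ at a rate less than one per step. Lemma~\ref{lem:rep} shows that it cannot make up the difference by returning to old ones.

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Set $s:=\lambda/(1-\lambda)+\varepsilon$ and $\ell:=sL$. Since $\lambda+\lambda s<s$, we can choose $\eta\le1/200$ with
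\begin{equation}\label{eq:gap}
\lambda\bigl(1+(1+2\eta)s\bigr)<(1-9\eta)s .
\end{equation}
Take $k$ large enough that $\ell\le2W$ and that Lemmas~\ref{lem:exp} and~\ref{lem:regular} apply, the latter with $M=1$.

Each time an assignment $\sigma_u$ is reached, query all clauses of $V(\sigma_u)$. By \ref{H1}, the run can be generated from these answers. The answers to the new queries are again independent Bernoulli variables with parameter $q$.

Suppose that $\Phi$ is expanding, that the run is regular, and that $\tau\ge\ell$. A clause of $V(\sigma_u)\setminus V(\sigma_{u-1})$ contains a variable changed at step $u$. A given variable belongs to a fraction $k/n$ of the clauses of $V(\sigma_u)$. By \eqref{eq:L} and \eqref{eq:regular}, the number of new queries up to time $\ell$ is at most
\[
\binom nk\Bigl(1+\frac kn\ch((0,\ell])\Bigr)\le\frac{\lambda L}q\bigl(1+(1+2\eta)s\bigr)=:K' .
\]
By Lemma~\ref{lem:rep}, the run has resampled at least $(1-9\eta)sL$ distinct clauses, and each of them gave a positive answer. So the first $K'$ new queries, completed by independent Bernoulli variables if there are fewer, have at least $(1-9\eta)sL$ positive answers. By \eqref{eq:gap} and Chernoff's bound, this has probability $e^{-\Omega(n)}$. Lemmas~\ref{lem:exp} and~\ref{lem:regular} now give $\PP(\tau\ge\ell)=O(n^{-2})$.
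\end{proof}

\section{Extension to Moser's recursive algorithm}\label{sec:rec}

Fix an order of $\cC$. In the recursive implementation \cite{Mos09}, the call $\Fix(C)$ resamples $C$ and then runs the following loop: while some violated clause of $\Phi$ shares a variable with $C$, call $\Fix$ on the first such clause. The main loop calls $\Fix$ on the first violated clause of $\Phi$, for as long as there is one.

This rule satisfies \ref{H1}, so Theorem~\ref{thm:fast} applies to it. For the lower bound we cannot take a union bound over all stacks. We use instead the fact that a loop does not depend on the part of the stack below it.

\begin{prop}\label{prop:rec}
Let $\lambda,\varepsilon,c$ be as in Theorem~\ref{thm:slow}, let $k$ be large enough, and let $\lambda\alpha_k\le\alpha\le2^k$. With probability $1-O(n^{-2})$, the formula is such that the recursive implementation satisfies
\[
\PP^\Phi(\tau\le T)\le n(1+T)e^{-cL}\qquad\text{for all }T\ge0 .
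\]
\end{prop}

\begin{proof}
\textit{A completed call creates no violated clause.}
This observation is Moser's \cite{Mos09}; we recall the argument. Let $E\in\Phi$ have a variable that is resampled during a completed call. Consider the last step of the call that resamples a variable of $E$, and let $\Fix(D)$ be the call that begins with this step. When $\Fix(D)$ returns, $E$ is satisfied, because it shares a variable with $D$. No later step of the original call affects it. Hence a clause of $\Phi$ violated after a call was already violated before it.

\head{Each loop is a search procedure}
Consider the main loop, or the loop of a call $\Fix(C)$, started from an assignment $\sigma$. At each step, list the clauses of $V(\text{current assignment})$ that meet the clause of the innermost open call. Then list those that meet the clause of the next open call, and so on, down to $C$. For the main loop, finish with all remaining violated clauses. The first listed clause that belongs to $\Phi$ is the one resampled next. Its position in the list determines which calls have returned.

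This search procedure is determined by $\sigma$ and, if there is one, by $C$. There are at most $2^n(1+|\cC|)\le4^n$ such procedures for large $n$. We may therefore assume that $\Phi$ satisfies the conclusion of Proposition~\ref{prop:uniform} for all of them. The whole algorithm is the main loop started from $\sigma_0$, so we may also assume \eqref{eq:early}. In particular, $\PP^\Phi(\tau<W)\le e^{-cL}$.

\head{Halting forces an event $B_t$}
Suppose that $W\le\tau\le T$. Define the length of a loop as the number of resamplings made inside it. The main loop has length at least $W$. Choose a loop of length at least $W$ that contains no other loop with this property. Each of its iterations consists of one resampling and a loop of length less than $W$, so it takes at most $W$ steps. Some iteration therefore ends exactly $t$ steps after the start of the loop, with $t\in[W,2W]$. By the first paragraph, $N_t=0$ for this loop. Thus $B_t$ occurs for the corresponding search procedure.

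At most $1+T$ loops start during the first $T$ steps. Each starts at a stopping time and evolves with fresh bits. A union bound over these loops and over $t$ gives
\[
\PP^\Phi(\tau\le T)\le e^{-cL}+(1+T)(W+1)e^{-cL}\le n(1+T)e^{-cL}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
The first assertion is Theorem~\ref{thm:fast} with $\lambda=1-\gamma$.

For the second, take $\lambda=1+\gamma$ and $\varepsilon=(\lambda-1-\log\lambda)/2$. If $\alpha\le2^k$, apply Theorem~\ref{thm:slow} or Proposition~\ref{prop:rec} with $T=e^{cL/2}=e^{cn/k^2}$, noting that $U_\tau=0$ when $\tau<\infty$. If $\alpha>2^k$, the expected number of solutions is $2^n(1-q)^{\binom nk}\le(2/e)^n$, so $\tau=\infty$ outside an event of exponentially small probability.

In every case the probability of failure is $O(n^{-2})$. The event $|\Phi|=\lfloor\alpha n\rfloor$ has probability of order $n^{-1/2}$, and conditionally on it $\Phi$ is uniform. This proves the last assertion.
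\end{proof}

\appendix
\section{Expansion of the random formula}\label{app:exp}

\begin{proof}[Proof of Lemma~\ref{lem:exp}]
Fix $1\le j\le2W$, and set $\rho:=2kj/n\le8/\sqrt k$. Draw $j$ independent uniform clauses, one variable at a time. Given the earlier draws, a variable has already appeared with probability at most $kj/(n-k)\le\rho$. If the clauses involve fewer than $(1-\eta)kj$ variables, this happens in more than $\eta kj$ of the $kj$ draws. That event has probability at most $2^{kj}\rho^{\eta kj}$.

The expected number of sets of $j$ clauses of $\Phi$ that violate expansion is therefore at most
\[
\frac{(\alpha n)^j}{j!}\,2^{kj}\rho^{\eta kj}
\le\Bigl(\frac{2ek\alpha}{\rho}\,2^k\rho^{\eta k}\Bigr)^j
\le\bigl(8^k\rho^{\eta k-1}\bigr)^j ,
\]
where we used $\alpha\le2^k$ and $2ek\le2^k$. For $k$ large in terms of $\eta$, we have $\eta k\ge3$ and $8^k(8/\sqrt k)^{\eta k-3}\le1$. The expectation is then at most
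\[
\rho^{2j}\le\Bigl(\frac{2kj}n\Bigr)^2\Bigl(\frac{64}k\Bigr)^{j-1}.
\]
For $k\ge128$, the sum over $j$ is $O(n^{-2})$.
\end{proof}

\begin{thebibliography}{CCS+17}

\bibitem[AC08]{AC08} D.~Achlioptas and A.~Coja-Oghlan. Algorithmic barriers from phase transitions. In \emph{Proc.\ FOCS}, 2008.

\bibitem[BHW03]{BHW03} W.~Barthel, A.~K. Hartmann and M.~Weigt. Solving satisfiability problems by fluctuations: the dynamics of stochastic local search algorithms. \emph{Phys.\ Rev.\ E} 67:066104, 2003.

\bibitem[BCS18]{BCS18} C.~Bordenave, P.~Caputo and J.~Salez. Random walk on sparse random digraphs. \emph{Probab.\ Theory Related Fields} 170, 2018.

\bibitem[CCS+17]{CCS17} J.~D. Catarata, S.~Corbett, H.~Stern, M.~Szegedy, T.~Vyskocil and Z.~Zhang. The Moser--Tardos resample algorithm: where is the limit? (An experimental inquiry). In \emph{Proc.\ ALENEX}, 2017.

\bibitem[CF14]{CF14} A.~Coja-Oghlan and A.~Frieze. Analyzing Walksat on random formulas. \emph{SIAM J.\ Comput.} 43, 2014.

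\bibitem[CHH17]{CHH17} A.~Coja-Oghlan, A.~Haqshenas and S.~Hetterich. Walksat stalls well below satisfiability. \emph{SIAM J.\ Discrete Math.} 31, 2017.

\bibitem[EL75]{EL75} P.~Erd\H{o}s and L.~Lov\'asz. Problems and results on 3-chromatic hypergraphs and some related questions. In \emph{Infinite and Finite Sets}, North-Holland, 1975.

\bibitem[GHJ26]{GHJ26} M.~Gao, K.~He and T.~Jiang. Tight variable-occurrence bounds and exponential separations for Moser--Tardos and WalkSAT on 3-CNF. arXiv:2611.09335, 2026.

\bibitem[GST16]{GST16} H.~Gebauer, T.~Szab\'o and G.~Tardos. The local lemma is asymptotically tight for SAT. \emph{J.\ ACM} 63, 2016.

\bibitem[Har16]{Har16} D.~G. Harris. Lopsidependency in the Moser--Tardos framework: beyond the lopsided Lov\'asz local lemma. \emph{ACM Trans.\ Algorithms} 13, 2016.

\bibitem[HLS23]{HLS23} K.~He, Q.~Li and X.~Sun. Moser--Tardos algorithm: beyond Shearer's bound. In \emph{Proc.\ SODA}, 2023. arXiv:2111.06527.

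\bibitem[KS11]{KS11} K.~Kolipaka and M.~Szegedy. Moser and Tardos meet Lov\'asz. In \emph{Proc.\ STOC}, 2011.

\bibitem[Mos09]{Mos09} R.~A. Moser. A constructive proof of the Lov\'asz local lemma. In \emph{Proc.\ STOC}, 2009.

\bibitem[MT10]{MT10} R.~A. Moser and G.~Tardos. A constructive proof of the general Lov\'asz local lemma. \emph{J.\ ACM} 57, 2010.

\bibitem[SM03]{SM03} G.~Semerjian and R.~Monasson. Relaxation and metastability in a local search procedure for the random satisfiability problem. \emph{Phys.\ Rev.\ E} 67:066103, 2003.

\bibitem[She85]{She85} J.~B. Shearer. On a problem of Spencer. \emph{Combinatorica} 5, 1985.

\bibitem[Sze13]{Sze13} M.~Szegedy. The Lov\'asz local lemma: a survey. In \emph{Proc.\ CSR}, 2013.

\end{thebibliography}

\end{document}
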